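\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{geometry,amsmath,amssymb,amsthm,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{condition}[theorem]{Condition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\def\R{\mathbb R}\def\C{\mathbb C}\def\Z{\mathbb Z}\def\T{\mathbb T}
\def\eps{\epsilon}\def\de{\partial}
\def\cA{\mathcal A}\def\cX{\mathcal X}\def\cY{\mathcal Y}\def\cT{\mathcal T}
\def\cL{\mathcal L}\def\cK{\mathcal K}\def\fm{\mathfrak m}
\renewcommand{\Re}{\operatorname{Re}}\renewcommand{\Im}{\operatorname{Im}}

\title{Chaotic leapfrogging of vortex rings in the three-dimensional Euler equations}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
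\maketitle

\begin{abstract}
We show that the Euler equations in $\R^3$ contain an exact $4N$-dimensional Hamiltonian system describing $N$ strongly interacting coaxial vortex rings. The rings are bounded by analytic vortex sheets, and the Kelvin--Helmholtz instability is used to determine their shapes from finitely many parameters. On this manifold of solutions we justify the classical leapfrogging system for all times, along every hyperbolic set that satisfies a sign condition. As a consequence, three rings of equal circulation can leapfrog in any prescribed order forever, and the Euler equations have a compact invariant set of finite-energy solutions, modulo translations, with positive topological entropy.
\end{abstract}

\section{Introduction and main results}

We study axisymmetric solutions $u=u_re_r+u_ze_z$ of the Euler equations
\begin{equation}\label{euler}
\de_tu+(u\cdot\nabla)u+\nabla p=0,\qquad \operatorname{div}u=0\qquad\text{in }\R^3 .
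\end{equation}
In the coordinates $x=(z,r^2/2)$ the meridional flow preserves area. It transports the measure $\mu=(\de_zu_r-\de_ru_z)\,dr\,dz$ with the velocity $\nabla^\perp\psi=(-\de_2\psi,\de_1\psi)$, where
\begin{equation}\label{kernel}
\psi(x)=\int K(x,x')\,d\mu(x'),\qquad
K=-\frac{rr'}{2\pi}\int_0^\pi\frac{\cos\theta\,d\theta}{\sqrt{(z-z')^2+r^2+r'^2-2rr'\cos\theta}} .
\end{equation}

Suppose that $\mu$ consists of $N\ge2$ rings with circulations $\Gamma_i$, thickness of order $\eps$, radii close to $1$ and mutual distances of order $d$. In the time $s=t/d^2$, their rescaled positions $q_i\in\R^2$ are expected to obey
\begin{equation}\label{limit}
\Gamma_i\dot q_i=-\nabla_{q_i}^\perp H_0,\qquad
H_0(q)=-\frac1{2\pi}\sum_{i<j}\Gamma_i\Gamma_j\log|q_i-q_j|+V(q),
\end{equation}
in a frame that moves along the axis with rescaled speed $c_\eps$. With $L=|\log\eps|$, there are two regimes in which interaction and self-induction balance:
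\begin{align*}
\text{(I)}\quad&\Gamma_i=1,& d&=L^{-1/2},& c_\eps&=L^{1/2}/4\pi,& V&=-\tfrac1{8\pi}\textstyle\sum_i q_{i,2}^2;\\
\text{(II)}\quad&\Gamma_i\ne0,& d&=L^{-1},& c_\eps&=0,& V&=\tfrac1{4\pi}\textstyle\sum_i\Gamma_i^2q_{i,2}.
\end{align*}
The first describes the leapfrogging predicted by Helmholtz \cite{He}. The second was introduced in \cite{MN}.

Meyer \cite{Me} derived \eqref{limit} in both regimes, on bounded time intervals, from a model in which the rings are replaced by bodies whose cross-sections are forced to stay circular. That model is a Hamiltonian ODE of dimension $4N$. We show that an ODE of this kind is contained exactly in \eqref{euler}, with no constraint imposed on the fluid. We then use it to follow the rings for infinite time, including along chaotic orbits of \eqref{limit}.

The rigidity comes from an instability. We bound each ring by a vortex sheet and let its interior rotate against the exterior flow. Every deformation of the cross-section then either grows or decays exponentially. A solution that stays nearly circular in both time directions has no freedom left in its shape, which is therefore a function of the positions and of one complex parameter $w_i$ per ring. This parameter describes a fast gyration of the core. It corresponds to the inertial oscillation of the bodies in \cite{Me}.

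The gyrations are neutral, and a chaotic motion of the rings could feed energy into them indefinitely. To avoid this, we show that their frequency increases with their amplitude. This convexity allows us to select their phases by minimizing an action, so that the amplitudes stay small forever.

In Section \ref{s2} we write the equations for the sheets in Hamiltonian form and compute their limit as $\eps\to0$. In Section \ref{s3} we construct the invariant manifold, and in Section \ref{s4} we pass to infinite times. In Section \ref{s5} we show that \eqref{limit} has a suitable horseshoe for three equal rings.

For the Euler equations, D\'avila, del Pino, Musso and Wei \cite{DDMW} constructed smooth leapfrogging solutions on bounded time intervals. General concentrated data were treated for short times by Butt\`a, Cavallaro and Marchioro \cite{BCM} and by Donati, Hientzsch, Lacave and Miot \cite{DHLM}. The closest earlier result is due to Garc\'ia, Hassainia and Hmidi \cite{GHH}. By a Nash--Moser scheme they obtained time-periodic leapfrogging of two vortex patches, for a set of parameters of asymptotically full measure. See \cite{JS} for the Gross--Pitaevskii equation and \cite{MS} for steady rings bounded by vortex sheets.

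Chaos in ODE models for three rings was studied in \cite{BB}, by separatrix splitting in a restricted problem, and in \cite{BKM}. Chaos of the time-dependent Euler flow, as opposed to chaos of particle paths, was obtained by Torres de Lizaur \cite{To} on Riemannian manifolds of high dimension. For the forced Navier--Stokes equations on tori, see \cite{NS}. We know of no earlier result of this type for \eqref{euler} in $\R^3$.

Several of our tools are classical. Center manifolds for ill-posed equations go back to Kirchg\"assner \cite{Ki} and Mielke \cite{Mi}. Duchon and Robert \cite{DR} constructed global vortex sheets near a flat one by selecting the decaying modes, and our Fourier estimate is modelled on theirs. The Hamiltonian formulation is a variant of those in \cite{BBr,Wa}, and the linear theory of circular sheets goes back to \cite{MT}. The a priori bound for minimizers is in the spirit of Aubry--Mather theory and of \cite{BK}.

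\subsection{The rings}

We identify $\R^2$ with $\C$ and write $\xi=(1+2\rho)^{1/2}e^{i\theta}$, so that $d\xi=d\rho\,d\theta$. A \emph{shape} is a pair $\zeta=(\eta,g)$ of small real-analytic functions of $\theta$ with mean zero. It defines a domain $D_\zeta=\{\rho<\eta(\theta)\}$ with boundary $\Xi_\zeta=(1+2\eta)^{1/2}e^{i\theta}$, and a measure
\[
\mu_\zeta=-2\cdot 1_{D_\zeta}\,d\xi+(\Xi_\zeta)_\#\big((2+g)\,d\theta\big)
\]
of total mass $2\pi$. We call $\zeta$ \emph{centered} if $\fm(\zeta):=\int\xi\,d\mu_\zeta=0$.

Fix $\alpha_1,\dots,\alpha_N>0$. We look for solutions with vorticity
\begin{equation}\label{ansatz}
\mu=\sum_i\frac{\Gamma_i}{2\pi}(T_i)_\#\mu_{\zeta_i},\qquad
T_i\xi=(0,\tfrac12)+d\,(q_i+c_\eps s\,e_1)+\eps\alpha_i\xi ,
\end{equation}
where the $\zeta_i$ are centered. Thus $q_i$ is the rescaled barycenter of the vorticity of the $i$-th ring. We set
\[
\delta=\eps^2/d^2,\qquad \nu_i=\Gamma_i/(2\pi\alpha_i^2).
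\]
Throughout we assume the following condition, which holds for almost all $\alpha_i$.

\begin{condition}\label{nonres}
$\sum_ik_i\nu_i\neq0$ for all $k\in\Z^N$ with $0<\sum_i|k_i|\le5$.
\end{condition}

By a \emph{sheet solution} we mean a finite-energy velocity with vorticity \eqref{ansatz} that is $C^1$ up to the sheets from both sides and solves \eqref{euler} classically off the sheets. We also require that the sheets move with the normal velocity of the fluid and that the pressure is continuous across them. In particular, it is a weak solution in $\R^3$.

\subsection{Main results}

System \eqref{limit} is Hamiltonian for $\sigma=\sum_i\Gamma_i\,dq_{i,1}\wedge dq_{i,2}$, with the convention $\sigma(X_0,\cdot)=dH_0$. It is invariant under common translations along $e_1$ and conserves $P=\sum_i\Gamma_iq_{i,2}$. Let $U\subset\R^{2N}$ be an open set that is invariant under these translations. We assume that its closure is free of collisions and is compact modulo translations.

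\begin{theorem}[Exact reduction]\label{T1}
Consider either regime and let $k\ge2$. There are $r_0>r_0'>0$ such that for small $\eps$ there exist, on
\[
M=U\times\{w\in\C^N:\ |w_i|<r_0\},
\]
a $C^k$ family of centered shapes $\zeta^\eps_i(q,w)$, a symplectic form $\Omega_\eps$ and a Hamiltonian $H_\eps$, all translation invariant, with the following properties.
\begin{itemize}
\item[a)] Every trajectory of $(M,\Omega_\eps,H_\eps)$ defines a sheet solution through \eqref{ansatz}. This solution conserves its kinetic energy.
\item[b)] Let $q:[0,S]\to U$ solve \eqref{limit}. If $q_\eps(0)\to q(0)$ and $|w_\eps(0)|\le r_0'$, then for small $\eps$ the trajectory $(q_\eps,w_\eps)$ exists on $[0,S]$, and $q_\eps\to q$ in $C^1([0,S])$.
\end{itemize}
\end{theorem}

\subsubsection{Infinite times}

Fix a value of $P$, and let $Q$ be the quotient of the corresponding level set by translations. It is an affine symplectic space of dimension $2N-2$. Let $\phi^s$ be the flow of \eqref{limit} on $Q$.

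Let $\Lambda\subset\{H_0=E_0\}\subset Q$ be a compact invariant set without equilibria which is hyperbolic within its energy level, with stable and unstable bundles $E^s,E^u$. The symplectic complement $E^c$ of $E^s\oplus E^u$ is an invariant bundle of planes containing $X_0$. Let $Y\in E^c$ be the vector orthogonal to $X_0$ with $dH_0(Y)=1$. Then
\begin{equation}\label{shear}
D\phi^s\,Y(q)=Y(\phi^sq)+a(q,s)\,X_0(\phi^sq)
\end{equation}
for a continuous additive cocycle $a$.

\begin{definition}
$\Lambda$ has \emph{positive shear} if $\inf_{q\in\Lambda}a(q,s)\to\infty$ as $s\to\infty$.
\end{definition}

For a periodic orbit this says that the period has a negative derivative with respect to the energy.

\begin{theorem}[Validity for all times]\label{T2}
Consider either regime, and let $\Lambda$ have positive shear. For every $\beta>0$ there is $\eps_0>0$ such that the following holds for $\eps<\eps_0$. For every orbit $q_0$ in $\Lambda$ there are a sheet solution, defined for all $t\in\R$, and a Lipschitz time change $\varsigma$ such that
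\[
|q(s)-q_0(\varsigma(s))|\le\beta,\qquad|\varsigma'(s)-1|\le\beta,\qquad\|\zeta_i(s)\|_{\cX}\le\beta\qquad\text{for all }s\in\R .
\]
Here positions are compared in $Q$, and $\cX$ is the space of analytic functions defined below. If $q_0$ is periodic, the solution can be taken periodic modulo translations.

All these solutions lie in an invariant set $\cK_\eps$ of velocity fields that is compact in $L^2(\R^3)$ modulo axial translations. The Euler dynamics on $\cK_\eps$ is a continuous flow, and in the time $s$
\[
\liminf_{\eps\to0}h_{\rm top}(\cK_\eps)\ge h_{\rm top}(\Lambda).
\]
\end{theorem}

\subsubsection{Leapfrogging}

Now consider regime (I) with $P=0$. For two rings, every orbit of \eqref{limit} in $Q$ is periodic, and the rings pass through each other in turn.

\begin{corollary}\label{C}
For $N=2$, every orbit of \eqref{limit} is followed for all times by a sheet solution that is periodic modulo translations, for every sufficiently small $\eps$.
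\end{corollary}

For three rings and each energy $E_0$ there are three distinguished periodic orbits $O_1,O_2,O_3$. On $O_k$, the ring $k$ stays at the common barycenter and the other two leapfrog around it. Our main result is that the rings can exchange these roles at will.

\begin{theorem}[Chaotic leapfrogging]\label{T3}
Let $N=3$ and let $E_0$ be large. For every $\beta>0$ there are $C,\eps_0>0$ such that the following holds for $\eps<\eps_0$. Given any sequences $k_n\in\{1,2,3\}$ and $m_n\in\Z_{\ge1}$, $n\in\Z$, there are
\begin{itemize}
\item a sheet solution of \eqref{euler}, defined for all $t\in\R$, and
\item successive intervals $I_n$ of the time $s$, separated by gaps of length at most $C$,
\end{itemize}
such that during $I_n$ the configuration $q$ stays within distance $\beta$ of $O_{k_n}$ and goes around it $m_n$ times. Periodic sequences are realized by solutions that are periodic modulo translations.

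Moreover, the Euler flow has an invariant set $\cK_\eps$, compact in $L^2(\R^3)$ modulo axial translations, with $h_{\rm top}(\cK_\eps)\ge1/C$.
\end{theorem}

\begin{remark}\rm
These theorems concern specially prepared rings. The vorticity in each core has the opposite sign to that on its sheet, and the solutions are Kelvin--Helmholtz unstable. We make no claim about smooth or general concentrated data. On the other hand, the chaos is not produced by non-uniqueness of weak solutions: on $\cK_\eps$ the velocity field at one time determines the motion through a smooth ODE.
\end{remark}

\textbf{General notation.} Brackets $\langle\cdot\rangle$ denote the mean of the two one-sided limits on a sheet. Let $\cA^k$ be the closure of the trigonometric polynomials in the norm
\[
|f|_k=\sup_n(1+|n|)^ke^{|n|}|f_n|.
\]
It is a Banach algebra for $k\ge2$. We write $\cX$ and $\cY$ for the real mean-free pairs in $\cA^4\times\cA^3$ and in $\cA^3\times\cA^2$, respectively.

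For functions on $M$, the symbols $o(1)$ and $O(\cdot)$ refer to $\eps\to0$ and include derivatives up to a fixed large order. Finitely many steps lose derivatives or shrink the domain slightly. We compensate by choosing $k$ and $U$ large enough at the outset.

\section{The equations for the sheets}\label{s2}

\subsection{Hamiltonian formulation}

Let $E(q,\zeta)=-\frac12\iint K\,d\mu\,d\mu$. The kinetic energy is $2\pi E$. We set $H_\eps=E-c_\eps P-C_\eps$, with a constant $C_\eps$ chosen below, and $\Psi_i=\frac{2\pi}{\Gamma_i}\psi\circ T_i$. A stream function $\Theta(\xi)$ moves particles according to $\dot\theta=\de_\rho\Theta$, $\dot\rho=-\de_\theta\Theta$. Its action on a shape is
\[
\cT_\zeta[\Theta]=-\de_\theta\big(\Theta\circ\Xi_\zeta,\ (2+g)\,\langle\de_\rho\Theta\rangle\circ\Xi_\zeta\big).
\]
We consider the system
\begin{equation}\label{sys}
\Gamma_i\dot q_i=-\nabla^\perp_{q_i}H_\eps,\qquad
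\delta\,\dot\zeta_i=F_{\eps,i}:=\nu_i\,\cT_{\zeta_i}[\Psi_i+\ell_i].
\end{equation}
Here $\ell_i$ is the linear function with
\[
\nabla^\perp\ell_i=-\frac{\sqrt\delta}{\nu_i\alpha_i}(\dot q_i+c_\eps e_1),
\]
and $\dot q_i$ is given by the first equation. In the moving coordinate $\xi$, fluid particles have the velocity $\delta^{-1}\nu_i\nabla^\perp(\Psi_i+\ell_i)$.

Define a constant antisymmetric form on mean-free pairs by
\[
\varpi(\zeta',\zeta'')=\int_0^{2\pi}\big(g''\,\de_\theta^{-1}\eta'+\eta''\,\de_\theta^{-1}g'-2\eta''\,\de_\theta^{-1}\eta'\big)\,d\theta ,
\]
and let $\varpi_i$ be this form in the variable $\zeta_i$.

\begin{lemma}\label{ham}
\begin{itemize}
\item[a)] $d\fm(\zeta_i)F_{\eps,i}=0$.
\item[b)] On centered shapes, \eqref{sys} is the Hamiltonian system of $H_\eps$ for the form
\[
\Omega=\sigma+\delta\sum_i\frac{\Gamma_i\alpha_i^2}{2\pi}\,\varpi_i .
\]
\item[c)] A solution of \eqref{sys} with small centered shapes, of class $C^1$ with values in $\cX$, defines a sheet solution.
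\end{itemize}
\end{lemma}

\begin{proof}
By the symmetry of $K$, a displacement $W$ of the vorticity changes $E$ to first order by $-\int W\cdot\langle\nabla\psi\rangle\,d\mu$. A variation $\mu'$ of the density changes it by $-\int\psi\,d\mu'$.

a) Integration by parts gives $d\fm(\zeta)\cT_\zeta[\Theta]=\int\langle\nabla^\perp\Theta\rangle\,d\mu_\zeta$. Taking for $W$ a translation of the $i$-th ring, we find
\[
\Gamma_i(\dot q_i+c_\eps e_1)=-\nabla_{q_i}^\perp E=\frac{d\,\Gamma_i^2}{4\pi^2\eps\alpha_i}\int\langle\nabla^\perp\Psi_i\rangle\,d\mu_{\zeta_i}.
\]
This says exactly that $\int\langle\nabla^\perp(\Psi_i+\ell_i)\rangle\,d\mu_{\zeta_i}=0$.

b) From the definitions,
\[
\varpi(\cT_\zeta[\Theta],\zeta'')=-\int\Big(g''\,\Theta+\eta''\big((2+g)\langle\de_\rho\Theta\rangle-2\Theta\big)\Big)\circ\Xi_\zeta\;d\theta ,
\]
where the composition applies to $\Theta$ and its derivative. For $\Theta=\Psi_i$, the right-hand side equals $(2\pi/\Gamma_i)^2\,d_{\zeta_i}E(\zeta'')$. For $\Theta=\ell_i$ it equals $-\nabla\ell_i\cdot d\fm(\zeta_i)\zeta''$, which vanishes on variations tangent to the constraint. This proves b).

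c) The velocity defined by \eqref{kernel} is smooth up to the analytic sheets from both sides and is $O(|(z,r)|^{-3})$ at infinity. The equation for $\eta_i$ is the kinematic boundary condition. Off the sheets the density of $\mu$ in the coordinates $x$ is locally constant, so $\de_tu+u\cdot\nabla u$ is curl-free there. It is a gradient $-\nabla p$ in each component, because the circulations $\Gamma_i$ are constant.

Let $X(t,\theta)$ be our parametrization of the $i$-th sheet in the $(z,r)$-plane. Since $u^\pm-\de_tX$ is tangential, \eqref{euler} gives on both sides
\[
\de_t(u^\pm\cdot\de_\theta X)=\de_\theta\big(u^\pm\cdot\de_tX-\tfrac12|u^\pm|^2-p^\pm\big).
\]
The jump of $u\cdot\de_\theta X$ is $\frac{\Gamma_i}{2\pi}(2+g_i)$. Also $\langle u\rangle-\de_tX=\langle d\theta/dt\rangle\,\de_\theta X$, where $d\theta/dt$ is the angular velocity of the particles. Subtracting the two identities and using the equation for $g_i$, we get $\de_\theta(p^+-p^-)=0$. Adding a function of time to the pressure inside each ring makes $p$ continuous.
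\end{proof}

\subsection{Convergence of the equations}

For a single planar core we set
\[
\Psi^0_\zeta=\frac1{2\pi}\log|\cdot|*\mu_\zeta,\qquad F^0(\zeta)=\cT_\zeta[\Psi_\zeta^0],\qquad e(\zeta)=-\frac12\int\Psi^0_\zeta\,d\mu_\zeta+\text{const},
\]
with $e(0)=0$. As above, $\varpi(F^0,\cdot)=de$.

\begin{proposition}\label{conv}
There is a ball $B\subset\cX$ around $0$ such that for small $\eps$ the maps $H_\eps$ and $F_{\eps,i}$ are analytic on $U\times B^N$, with values in $\R$ and $\cY$. For suitable $C_\eps$,
\[
H_\eps\to H_0(q)+\sum_i\Big(\frac{\Gamma_i}{2\pi}\Big)^2e(\zeta_i),\qquad F_{\eps,i}\to\nu_iF^0(\zeta_i),
\]
uniformly and with all derivatives.
\end{proposition}

\begin{proof}
We show convergence on a fixed complex neighborhood. Cauchy's estimates then give the derivatives.

\emph{Step 1: three singular integrals.} Let $Z=e^{i\theta}+h$ with $h$ small in $\cA^4$. We claim that the operators with kernels
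\[
\frac1{Z(\theta)-Z(\theta')},\qquad\frac1{\bar Z(\theta)-\bar Z(\theta')},\qquad\log|Z(\theta)-Z(\theta')|
\]
are bounded on $\cA^3$ and holomorphic in $(h,\bar h)$, regarded as independent variables. The first two are understood as principal values.

Put $\Delta h=(h(\theta)-h(\theta'))/(e^{i\theta}-e^{i\theta'})$. Expanding in $\Delta h$, and using conjugation symmetry, it suffices to bound
\[
\int \mathsf k(\theta,\theta')\,(\Delta h)^pf(\theta')\,d\theta',\qquad \mathsf k\in\Big\{1,\ \frac1{e^{i\theta}-e^{i\theta'}},\ \log|e^{i\theta}-e^{i\theta'}|\Big\}.
\]
Each $\mathsf k$ maps $e^{il\theta'}$ to a uniformly bounded multiple of $e^{il\theta}$, or of $e^{i(l-1)\theta}$ for the second kernel. Moreover $\Delta e^{in\theta}$ is, up to sign, a sum of $|n|$ monomials $e^{i(l\theta+l'\theta')}$ with $l+l'=n-1$. Hence the Fourier coefficients of the integral are dominated by a constant times the convolution of $(|f_n|)$ with $p$ copies of $(|nh_n|)$, shifted by at most $p+1$. Its norm in $\cA^3$ is therefore at most $C^{p+1}|h|_4^p|f|_3$. The series converge, which proves the claim.

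\emph{Step 2: analytic coefficients and area integrals.} Call a kernel \emph{admissible} if it has the form
\[
\mathsf k(Z,Z')=\frac{A_1}{Z-Z'}+\frac{A_2}{\bar Z-\bar Z'}+A_3\log|Z-Z'|+A_4,
\]
where the $A_l$ are bounded and holomorphic in the four real coordinates of $(Z,Z')$ on a fixed large polydisc. Expanding the $A_l$ in power series and using the algebra property, we extend Step 1 to all admissible kernels. The bounds are linear in $\sup|A_l|$.

Area integrals reduce to boundary integrals. For a domain $D$ and $Z\in\overline D$, the divergence theorem gives
\[
\int_D\mathsf k(Z,Z')\,dZ'=\int_{\de D}\tilde{\mathsf k}(Z,Z')\,(Z'-Z)\cdot n'\,d\mathcal H^1(Z'),
\]
where
\[
\tilde{\mathsf k}(Z,Z')=\int_0^1t\,\mathsf k\big(Z,Z+t(Z'-Z)\big)\,dt
\]
is again admissible. Applying this identity twice treats double area integrals.

\emph{Step 3: the kernel $K$.} Write $X=z+ir$. The classical expansion of the elliptic integrals in \eqref{kernel}, see \cite[Section 4]{Me}, gives
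\[
K=A(X,X')\log|X-X'|+A'(X,X')
\]
near the diagonal at $r=1$. Here $A,A'$ are analytic and invariant under axial translations, and $A(X,X)=r/2\pi$.

On the $i$-th ring let $R_i=(1+2d\,q_{i,2})^{1/2}$ and
\[
Z(\xi)=\frac{X(T_i\xi)-X(T_i0)}{\eps\alpha_i}.
\]
This map and its inverse tend to the identity on bounded complex sets. Since $\eps L\to0$, the kernel between two points of this ring is
\[
K=-\frac{R_iL}{2\pi}+\text{const}+\Big(\frac1{2\pi}+o(1)\Big)\log|Z-Z'|+o(1).
\]
Since $\eps/d\to0$ and $d\log d\to0$, the kernel between rings $i\ne j$ is
\[
K=\text{const}+\frac1{2\pi}\log|q_i-q_j|+o(1).
\]
The constants depend only on $\eps,i,j$. The terms $o(1)$ are holomorphic in $q$ and in the two rescaled points, and they tend to zero uniformly on fixed complex neighborhoods.

By the Plemelj formula, $\langle\nabla\Psi_i\rangle\circ\Xi_{\zeta_i}$ is given by principal value integrals. By Step 2 it depends holomorphically on $(q,\zeta)$ with values in $\cA^3$, and it converges to $\langle\nabla\Psi^0_{\zeta_i}\rangle\circ\Xi_{\zeta_i}$. Consequently $\cT_{\zeta_i}[\Psi_i]\to F^0(\zeta_i)$ in $\cY$. In the same way,
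\[
E=\text{const}+\frac L{4\pi}\sum_i\Gamma_i^2R_i-\frac1{2\pi}\sum_{i<j}\Gamma_i\Gamma_j\log|q_i-q_j|+\sum_i\Big(\frac{\Gamma_i}{2\pi}\Big)^2e(\zeta_i)+o(1).
\]
Inserting $R_i=1+d\,q_{i,2}-\frac12d^2q_{i,2}^2+O(d^3)$ gives the limit of $H_\eps$ in both regimes. Finally, $\nabla\ell_i=O(\sqrt\delta\,(1+c_\eps))\to0$.
\end{proof}

\subsection{The linearization at a circular core}

For $\zeta=0$, the function $\Psi^0$ equals $-\rho$ inside the unit disc and $\frac12\log(1+2\rho)$ outside. Thus $F^0(0)=0$. Perturb the shape by $(\eta_n,g_n)e^{in\theta}$ with $n\ge1$. Then $\Psi^0$ changes by $A|\xi|^ne^{in\theta}$ inside and by $A'|\xi|^{-n}e^{in\theta}$ outside.

Continuity on the boundary gives $A-\eta_n=A'+\eta_n$. To first order, $2+g$ is $1+2\eta$ times the jump of $\de_\rho\Psi^0$, which gives $g_n=2\eta_n-n(A+A')$. Therefore the variations of $\Psi^0\circ\Xi$ and of $\langle\de_\rho\Psi^0\rangle\circ\Xi$ have the coefficients
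\begin{equation}\label{var}
\frac{2\eta_n-g_n}{2n}\qquad\text{and}\qquad(n-1)\eta_n .
\end{equation}
So $\cL=DF^0(0)$ acts by
\begin{equation}\label{lin}
\cL\binom{\eta_n}{g_n}=-i\begin{pmatrix}1&-\frac12\\2n(n-1)&0\end{pmatrix}\binom{\eta_n}{g_n}.
\end{equation}
For $n\geq2$ its eigenvalues are $-\frac i2\pm\sqrt{n^2-n-\frac14}$.

Let $\cX_h\subset\cX$ and $\cY_h\subset\cY$ consist of the modes $|n|\ge2$.

\begin{lemma}\label{maxreg}
Let $\nu\ne0$. There are $\lambda_0,C>0$ such that the following holds for $0\le\lambda\le\lambda_0$. If $f\in C(\R;\cY_h)$ satisfies $\|f(\tau)\|_\cY\le e^{\lambda|\tau|}$, then $v'=\nu\cL v+f$ has exactly one solution $v\in C(\R;\cX_h)$ that is $O(e^{\lambda|\tau|})$. It satisfies $\|v(\tau)\|_\cX\le Ce^{\lambda|\tau|}$.
\end{lemma}

\begin{proof}
In the variables $(n\eta_n,g_n)$, the matrix in \eqref{lin} divided by $n$ converges to a matrix with distinct eigenvalues. Hence the matrices with $n\ge2$ are diagonalizable with uniformly bounded condition numbers. The real parts of the eigenvalues of $\cL$ have modulus at least $n/2$.

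In these variables each mode has a unique slowly growing solution, and
\[
|v_n(\tau)|\le C\int e^{-|\nu|n|\tau-\tau'|/2}\,|f_n(\tau')|\,d\tau' .
\]
This gains a factor $1/n$. The norms are suprema over $n$, so the estimate follows. The weighted coefficients of $f$ tend to zero uniformly on compact time intervals. The same is then true for $v$, and $v$ is continuous in $\cX_h$.
\end{proof}

\section{Reduction to an ODE}\label{s3}

\subsection{The invariant manifold}

We have
\[
\fm(\zeta)=\int e^{i\theta}\big[(2+g)(1+2\eta)^{1/2}-\tfrac23(1+2\eta)^{3/2}\big]\,d\theta=2\pi g_{-1}+O(\|\zeta\|_\cX^2).
\]
The equation $\fm=0$ therefore determines $g_{\pm1}$. Small centered shapes are parametrized analytically by $w=\eta_1\in\C$ and the remaining modes $v\in\cX_h$. By Lemma \ref{ham}\,a), it suffices to solve the equations for $q$, $w_i$ and $v_i$. In the fast time $\tau=s/\delta$ their linear part, for $\eps=0$, is
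\begin{equation}\label{linpart}
q'=0,\qquad w_i'=-i\nu_iw_i,\qquad v_i'=\nu_i\cL v_i .
\end{equation}

We use the global center manifold theorem of Vanderbauwhede and Iooss \cite[Theorems 1 and 2]{VI}. Its hypothesis (H) holds for \eqref{linpart} by Lemma \ref{maxreg}, and its conclusion reads as follows.

\begin{quote}
Add to \eqref{linpart} a bounded Lipschitz map $G$ from $\R^{2N}\times\C^N\times\cX_h^N$ to $\R^{2N}\times\C^N\times\cY_h^N$, whose Lipschitz constant lies below a threshold depending on $k$. Assume that $G$ is $C^k$ with bounded derivatives on $\{\max_i\|v_i\|<r_0\}$, where $r_0>C\sup\|G\|$. Then the solutions on $\R$ with sufficiently slow exponential growth fill the graph $v=v_G(q,w)$ of a $C^k$ function with bounded derivatives, and $\|v_G\|\le C\sup\|G\|$. Every solution of the ODE for $(q,w)$ obtained by inserting $v_G$ gives a solution of the full equation.
\end{quote}

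The graph is obtained from a uniform contraction in an exponentially weighted space. Its $C^k$ bounds depend only on those of $G$, and $v_G$ depends continuously on $G$ in the supremum norm.

\begin{proposition}\label{cm}
For small $r_0$ and $\eps$ there is a translation invariant $C^k$ function $v^\eps(q,w)$ on $M$ whose graph is locally invariant under \eqref{sys}. Moreover
\[
v^\eps_i(q,w)=v_*(w_i)+o(1),
\]
where $v_*(w)=O(|w|^2)$ is a rotation equivariant center manifold of $\zeta'=F^0(\zeta)$.
\end{proposition}

\begin{proof}
Let $\chi$ be a smooth cutoff that equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. Put $\chi_i=\chi(|w_i|/r_0)\,\chi(\|v_i\|/r_0)$. Multiply the nonlinear part of $\nu_iF^0(\zeta_i)$ by $\chi_i$. Multiply the differences $F_{\eps,i}-\nu_iF^0$, and the right-hand side of the equation for $q'$, by $\prod_j\chi_j$ and by a translation invariant cutoff in $q$ that equals $1$ on $U$.

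By Proposition \ref{conv}, the resulting map $G_\eps$ has size $O(r_0^2)+o(1)$ and Lipschitz constant $O(r_0)+o(1)$. It converges with all derivatives on $\{\max_i\|v_i\|<r_0\}$. The theorem applies, and over $M$ all cutoffs equal $1$ on the graph.

The graphs converge uniformly and are bounded in $C^k$, so they converge in $C^{k-1}$. The limiting equations decouple and commute with rotations of each core. The form of the limit and the symmetries follow from the uniqueness of the graph.
\end{proof}

We denote the shapes with coordinates $(w_i,v_i^\eps(q,w))$ by $\zeta_i^\eps(q,w)$.

\subsection{The gyration of a single core}

\begin{lemma}\label{freq}
On the graph of $v_*$, the form $\varpi$ is nondegenerate near $w=0$, and $e=4\pi|w|^2+O(|w|^3)$. Each solution on this graph is a rigid rotation, with angular velocity
\[
\omega=1+|w|^2+O(|w|^3).
\]
\end{lemma}

\begin{proof}
The tangent space at $0$ is given by $\eta=2\Re(we^{i\theta})$ and $g=0$. On it $\varpi=-2\int\eta''\de_\theta^{-1}\eta'$, which is nondegenerate. By \eqref{var} and $de=\varpi(F^0,\cdot)$, the quadratic part of $e$ there is $\int\eta^2=4\pi|w|^2$.

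The flow preserves $e$ and commutes with rotations. Hence $|w|$ is constant and $w'=-i\omega w$, where $\omega=1+O(|w|^2)$ depends only on $|w|$.

To compute $\omega$, put $\hat\Psi=\Psi^0_\zeta-\frac\omega2|\xi|^2$. Then $\cT_\zeta[\hat\Psi]=0$. The two components of this equation say that
\begin{equation}\label{bern}
\hat\Psi\quad\text{and}\quad|\nabla\hat\Psi^{\rm out}|^2-|\nabla\hat\Psi^{\rm in}|^2\quad\text{are constant on }\de D_\zeta .
\end{equation}

Rotate the core so that the centroid of $D_\zeta$ is a real number $l>0$. Then $l=2|w|+O(|w|^2)$. We use polar coordinates $\xi-l=\varrho e^{i\theta}$. To first order, $D_\zeta$ is a translated disc. By equivariance the quadratic part of its deformation contains only the harmonics $0$ and $\pm2$, and the first of these is excluded because the area is $\pi$. So the boundary is
\[
\varrho=1+l^2\Re(be^{2i\theta})+O(l^3),\qquad b\in\C .
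\]
The remainder is controlled in $C^4$, so the expansions below hold in $C^1$ up to the boundary by Schauder estimates.

Outside the core, $\Psi^0_\zeta-\log\varrho$ is bounded and harmonic. Since $\fm=0$, it equals $l\cos\theta/\varrho+O(\varrho^{-2})$ at infinity. By \eqref{bern}, its boundary values are $\omega l\varrho\cos\theta+\text{const}+O(l^4)$. The bounded harmonic extension of $\varrho\cos\theta$ to the exterior is
\[
\frac{\cos\theta}\varrho+l^2\Re\Big(\frac{be^{i\theta}}\varrho+\frac{be^{3i\theta}}{\varrho^3}\Big)+O(l^3).
\]
Comparing the coefficients of $1/\varrho$ gives $\omega(1+bl^2)=1+O(l^3)$. In particular $b$ is real. We also obtain, on the boundary,
\[
|\nabla\hat\Psi^{\rm out}|^2=4l^2\cos^2\theta+O(l^3).
\]

Inside the core $\Delta\hat\Psi=-2(1+\omega)$, so
\[
\hat\Psi=-(1+\omega)\big(\tfrac12\varrho^2-bl^2\varrho^2\cos2\theta\big)+\text{const}+O(l^3).
\]
On the boundary this gives $|\nabla\hat\Psi^{\rm in}|^2=(1+\omega)^2(1-2bl^2\cos2\theta)+O(l^3)$.

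The coefficient of $l^2\cos2\theta$ in the second condition of \eqref{bern} is therefore $2+8b$, and it must vanish. Hence $b=-\frac14$ and $\omega=1+\frac14l^2+O(l^3)$.
\end{proof}

A rotation invariant area form on a disc becomes standard after a radial change of variables. After such a change and possibly a reflection, both independent of $\eps$, we may write $w_i=\sqrt{2j_i}\,e^{-i\varphi_i}$ and assume that on the limiting graph
\[
\sum_i\frac{\Gamma_i\alpha_i^2}{2\pi}\varpi_i=\sigma_1:=\sum_id\varphi_i\wedge dj_i,\qquad\Big(\frac{\Gamma_i}{2\pi}\Big)^2e=h_i(j_i).
\]
The derivative $h_i'$ is positive because $e$ is positive definite. It is the modulus of the frequency, so $h_i'=|\nu_i|\omega$. Lemma \ref{freq} now yields
\begin{equation}\label{convex}
h_i'(0)=|\nu_i|,\qquad h_i''(0)>0 .
\end{equation}
We write $h'$ for the vector $(h_i'(0))$ and $h''$ for the diagonal matrix with entries $h''_i(0)$.

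\begin{proof}[Proof of Theorem \ref{T1}]
Let $\Omega_\eps$ and $H_\eps$ be the pullbacks of $\Omega$ and $H_\eps$ to $M$. The constant form $\varpi$ has the primitive $\frac12\varpi(\zeta,\cdot)$. Propositions \ref{conv} and \ref{cm} therefore give
\begin{equation}\label{red}
\Omega_\eps=\sigma+\delta(\sigma_1+d\vartheta_\eps),\qquad H_\eps=H_0(q)+\sum_ih_i(j_i)+o(1),
\end{equation}
with a translation invariant one-form $\vartheta_\eps=o(1)$ that vanishes on the generator of translations. Rescaling the $w$-directions by $\delta^{-1/2}$ shows that $\Omega_\eps$ is nondegenerate.

The vector field \eqref{sys} is tangent to the graph. By Lemma \ref{ham}\,b), its restriction is the Hamiltonian vector field of $H_\eps$ for $\Omega_\eps$. It conserves $H_\eps$ and $P$, and hence $E$. Together with Lemma \ref{ham}\,c), this proves a).

The first equation in \eqref{sys} gives $\dot q=X_0(q)+o(1)$ uniformly on $M$. So, as long as the trajectory stays in $M$ and $s\le S$, the positions converge in $C^1$ and $H_0(q_\eps)$ changes by $o(1)$. By \eqref{red}, $\sum_ih_i(j_i)$ also changes by $o(1)$. This sum is comparable to $|w|^2$. If $r_0'$ is small, the trajectory therefore cannot leave $M$, which proves b).
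\end{proof}

\section{Passage to infinite times}\label{s4}

We now fix $P$ and divide by translations. Formula \eqref{red} remains true with $q$ in an open subset of $Q$, which we take to contain $\Lambda$.

\subsection{A normal form}

\begin{lemma}\label{nf}
After a change of variables of the form ${\rm id}+o(1)$, we have
\[
\Omega_\eps=\sigma+\delta\sigma_1,\qquad H_\eps=\bar H(q,j)+\mathcal R .
\]
Here $\bar H$ is a polynomial of degree two in $j$, and
\[
\bar H=H_0(q)+h'\cdot j+\tfrac12j\cdot h''j+o(1).
\]
The remainder $\mathcal R$ is the sum of a term $O(\delta^3)$ and a term $O(1)$ that vanishes to sixth order at $w=0$.
\end{lemma}

\begin{proof}
\emph{Step 1: the form.} We use Moser's argument. For $0\le t\le1$ we need a vector field $W$ with
\[
\big(\sigma+\delta\sigma_1+t\delta\,d\vartheta_\eps\big)(W,\cdot)=-\delta\vartheta_\eps .
\]
Write $W=(\delta W_q,W_w)$ and divide by $\delta$. The equation for $(W_q,W_w)$ then has the matrix $\sigma\oplus\sigma_1+o(1)$ and a right-hand side $o(1)$. Thus $W=o(1)$, and its flow removes $\vartheta_\eps$.

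\emph{Step 2: the Hamiltonian.} Let $\mathcal P$ be the space of real polynomials of degree at most five spanned by the monomials $w^m\bar w^{m'}$ with $m\ne m'$. For a function $f$, let $\pi f\in\mathcal P$ be the corresponding part of its Taylor polynomial at $w=0$. For $\chi\in\mathcal P$, let $\Phi_\chi$ be its time-one map in $\C^N$ with respect to $\sigma_1$.

Put $h=\sum_ih_i$. The derivative of $\chi\mapsto\pi(h\circ\Phi_\chi)$ at $0$ is $\chi\mapsto\pi\{h,\chi\}$. This map is triangular with respect to the degree, with diagonal entries $\pm ih'\cdot(m-m')$. These are nonzero by \eqref{convex} and Condition \ref{nonres}. By the implicit function theorem there is, for each $q$, a polynomial $\chi(q,\cdot)\in\mathcal P$ with
\[
\pi\big(H_\eps(q,\cdot)\circ\Phi_{\chi(q,\cdot)}\big)=0 .
\]
If $\pi H_\eps=\delta^po(1)$, then also $\chi=\delta^po(1)$.

For the form $\sigma+\delta\sigma_1$, the Hamiltonian $\delta\chi(q,w)$ has the vector field $(\delta\,\sigma^{-1}d_q\chi,\ \sigma_1^{-1}d_w\chi)$. Its time-one map is symplectic. It differs from $(q,w)\mapsto(q,\Phi_{\chi(q,\cdot)}w)$ by $\delta^{p+1}o(1)$. After composing with it we therefore have $\pi H_\eps=\delta^{p+1}o(1)$. We start from $p=0$ and repeat this step three times.
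\end{proof}

\subsection{Bounded orbits of a sequence of twist maps}

Let $\mathcal D=\{|x|,|y|,|I|\le1\}\times\T^N$, where $x,y\in\R^m$, $I\in\R^N$ and $\varphi\in\T^N=(\R/2\pi\Z)^N$. The case $m=0$ is allowed. We call a map \emph{exact} if it preserves $I\cdot d\varphi-y\cdot dx$ up to an exact form.

\begin{lemma}\label{twist}
For each $C_0$ there is $\gamma>0$ with the following property. Let $\Pi_n$, $n\in\Z$, be exact maps on $\mathcal D$ that are $\gamma$-close in $C^1$ to
\begin{equation}\label{model}
(x,y,I,\varphi)\mapsto(A_nx,\ A_n^{-T}y,\ I,\ \varphi+\theta_n+M_nI).
\end{equation}
Assume that $\|A_n\|\le\frac12$ and $\|A_n^{-1}\|\le C_0$, and that $M_n$ is symmetric with $C_0^{-1}\le M_n\le C_0$. The $\theta_n\in\R^N$ are arbitrary. Then there is a sequence $z_n\in\mathcal D$ with $z_{n+1}=\Pi_n(z_n)$ for all $n\in\Z$. If the data are periodic in $n$, this sequence can be chosen periodic.
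\end{lemma}

\begin{proof}
It suffices to treat periodic data, with a period $n_0$ that we may take larger than $\gamma^{-1/2}+1$. The general case follows by repeating longer and longer finite pieces periodically and passing to a limit.

\emph{Step 1: generating functions.} Denote the image of a point by primes, and let $D=\varphi'-\varphi-\theta_n$, lifted so that it is close to $M_nI$. For small $\gamma$, the quantities $(x,y',\varphi,D)$ are coordinates on a part of $\mathcal D$. They cover the set $\{|x|,|y'|,|D|\le2r_1\}\times\T^N$, where $r_1$ depends only on $C_0$. By exactness,
\[
y\cdot dx+x'\cdot dy'+I'\cdot d\varphi'-I\cdot d\varphi=dS_n,
\]
where
\[
S_n=y'\cdot A_nx+\tfrac12D\cdot M_n^{-1}D+s_n(x,y',\varphi,D)
\]
and $\|s_n\|_{C^2}\le C\gamma$. We cut off $s_n$ so that it vanishes outside this set and is unchanged for $|x|,|y'|,|D|\le r_1$.

Consider the action
\[
\mathcal S=\sum_{n\bmod n_0}\big(S_n(x_n,y_{n+1},\varphi_n,D_n)-x_n\cdot y_n\big)
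\]
under the constraint $\varphi_{n+1}=\varphi_n+\theta_n+D_n$ in $\T^N$. Its critical points with $|x_n|,|y_n|,|D_n|<r_1$ are orbits.

\emph{Step 2: the hyperbolic variables.} For the moment regard the pairs $(\varphi_n,D_n)$ as independent parameters. Criticality in $(x,y)$ means
\[
x_{n+1}=A_nx_n+\de_{y'}s_n,\qquad y_n=A_n^Ty_{n+1}+\de_xs_n .
\]
This is a contraction in the supremum norm. It has a unique solution, which is $O(\gamma)$ and depends in a $C^1$ way on the parameters. The critical value has the form
\[
\tfrac12\sum_nD_n\cdot M_n^{-1}D_n+\mathcal W(\varphi,D).
\]
Because we are at a critical point, the derivative of $\mathcal W$ with respect to $(\varphi_n,D_n)$ equals the corresponding partial derivative of $s_n$. It is $O(\gamma)$ and vanishes for $|D_n|\ge2r_1$. Hence an arbitrary change of one pair $(\varphi_n,D_n)$ changes $\mathcal W$ by at most $C\gamma$, uniformly in $n_0$.

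\emph{Step 3: minimization.} The critical value is coercive in $D$, so it attains its minimum under the constraint. Take any $p=\lceil\gamma^{-1/2}\rceil$ consecutive indices. Replace the $D_n$ with these indices by a common value $D_*$ such that
\[
pD_*\equiv\sum D_n\pmod{2\pi\Z^N},\qquad|D_*|\le\pi\sqrt N/p .
\]
Adjust the intermediate angles accordingly. This respects the constraint and changes only $p$ pairs. Minimality gives, for the sum over these indices,
\[
\sum|D_n|^2\le C/p+C\gamma p\le C\gamma^{1/2}.
\]
For small $\gamma$, all $D_n$ of the minimizer are therefore less than $r_1$, and the minimizer is an orbit.
\end{proof}

\subsection{Proof of Theorem \ref{T2}}

\emph{Step 1: a reference orbit.} Fix $T$ so large that $\|D\phi^s|_{E^s}\|\le\frac12$ and $a(\cdot,s)\ge0$ on $\Lambda$ for all $s\ge T$. Given the orbit $q_0$, choose times $t_n$ with
\[
T_n:=t_{n+1}-t_n\in[T,2T].
\]
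If $q_0$ is periodic, choose them so that the points $q^n=q_0(t_n)$ and the numbers $T_n$ are periodic in $n$. Write $X_n,Y_n$ for $X_0(q^n),Y(q^n)$, and put $a_n=a(q^n,T_n)\ge0$.

The Hamiltonian $\bar H(\cdot,0)$ converges to $H_0$. By the structural stability of hyperbolic sets \cite[Chapter 18]{KH}, its energy level $E_0$ contains an orbit $\bar q$, and there are times $s_n$, such that
\[
s_{n+1}-s_n=T_n+o(1),\qquad\bar q(s_n+s)=\phi^s(q^n)+o(1)\quad\text{for }0\le s\le3T .
\]
These data are periodic when $q_0$ is. All errors here and below are uniform in $n$ and in the orbit $q_0$.

\emph{Step 2: rescaling.} We work on the energy level $H_\eps=E_0$ and set
\[
q=\bar q(s)+\delta p,\qquad j=\delta J .
\]
We consider bounded $p$, and $J_i\in[\frac12,4]$. In this region $\mathcal R=O(\delta^3)$, together with its derivatives in $(q,\varphi,J)$. Also $\de_q\de_j\bar H=o(1)$. Taylor expansion of Hamilton's equations gives, for $s_n\le s\le s_{n+1}$,
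\begin{equation}\label{scaled}
\begin{aligned}
\dot p&=DX_0(\phi^{s-s_n}q^n)\,p+o(1),\\
\dot J&=o(1),\\
\dot\varphi&=\delta^{-1}\de_j\bar H(\bar q(s),0)+h''J+o(1).
\end{aligned}
\end{equation}
The errors are small in $C^1$ with respect to $(p,\varphi,J)$. The large term in the last equation depends only on time.

At time $s_n$, decompose
\[
p=p^h+p^XX_n+p^YY_n,\qquad p^h\in E^s\oplus E^u .
\]
The condition $H_\eps=E_0$ determines
\begin{equation}\label{energy}
p^Y=-h'\cdot J+o(1)
\end{equation}
as a function of the other variables. Let $\Sigma_n$ be the section $\{p^X=0\}$ of the energy level.

The vector $Y_n$ is $\sigma$-orthogonal to $E^s\oplus E^u$, and $E^s,E^u$ are isotropic. Take coordinates $x$ in an orthonormal basis of $E^s$ and $y$ in a suitably signed dual basis of $E^u$. Put $I=J-(2,\dots,2)$. Then, with no error,
\[
\Omega_\eps|_{\Sigma_n}=\delta^2\,(dy\wedge dx+d\varphi\wedge dI).
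\]
In these coordinates $D\phi^{T_n}$ acts on $E^s\oplus E^u$ as $(A_n,A_n^{-T})$, with $\|A_n\|\le\frac12$ and $\|A_n^{-1}\|\le C_0$.

\emph{Step 3: the maps between sections.} Start on $\Sigma_n$ at time $s_n$. By \eqref{scaled} and \eqref{shear}, at time $s_{n+1}$ we have, up to $o(1)$,
\[
(x,y)\to(A_nx,A_n^{-T}y),\qquad J\to J,\qquad\varphi\to\varphi+\text{const}+T_nh''J,\qquad p^X=a_np^Y .
\]
To reach $\Sigma_{n+1}$ we flow for a further time $\delta t'$, of either sign, now measuring $p$ from the fixed point $\bar q(s_{n+1})$. On this time scale,
\[
\frac{dp}{dt'}=X_{n+1}+o(1),\qquad\frac{d\varphi}{dt'}=h'+o(1),\qquad\frac{dJ}{dt'}=o(1).
\]
By \eqref{energy}, the section is reached transversally at $t'=a_n\,h'\cdot J+o(1)$. The map $\Pi_n:\Sigma_n\to\Sigma_{n+1}$ is therefore $o(1)$-close in $C^1$ to \eqref{model}, with
\[
M_n=T_n\,h''+a_n\,h'\otimes h' .
\]
By \eqref{convex} and $a_n\ge0$, these matrices are uniformly bounded and uniformly positive definite.

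The maps $\Pi_n$ are exact. Indeed, a primitive of $\sigma$ minus $\delta\,j\cdot d\varphi$ is a primitive of $\Omega_\eps$. Its integral over a closed loop in the energy level is preserved when the loop is moved along orbits. On $\Sigma_n$ it differs from $\delta^2(y\cdot dx-I\cdot d\varphi)$ by a closed form on the affine space $\{p^X=0\}$, and this form is exact.

Lemma \ref{twist} now gives a trajectory that crosses all the sections. Along it, $q$ stays within $O(\delta)$ of $\bar q$, up to a time shift $O(\delta)$ per step, and $j=O(\delta)$. In the original coordinates the positions are $o(1)$-close to $q_0$, and the shapes are $o(1)$. Let $\varsigma$ be the piecewise linear function that sends the crossing times to the $t_n$. By Theorem \ref{T1}\,a), the trajectory lifts to a global sheet solution with the asserted properties.

\emph{Step 4: entropy.} Let $\cK_\eps$ be the set of points whose trajectories stay for all times in a fixed compact neighborhood of $\Lambda\times\{0\}$ in the reduced manifold. It is compact and invariant.

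The map from $(q,w)$ to $u\in L^2(\R^3)$ is continuous by dominated convergence. It is injective, because the vorticity determines barycenters and shapes, and because the rings are distinguished by the pairs $(\Gamma_i,\alpha_i)$. So we may regard $\cK_\eps$ as a compact set of velocity fields modulo translations.

Let $h_0<h_{\rm top}(\Lambda)$. There is $r_2>0$ such that, for arbitrarily large $S$, the set $\Lambda$ contains at least $e^{h_0S}$ orbits that are pairwise $r_2$-separated on $[0,S]$. Follow each of them by a solution as above, with $\varsigma(0)=0$ and $\beta\ll r_2$.

The functions $\varsigma(s)-s$ are $\beta$-Lipschitz. On $[0,2S]$ they can be sorted into at most $Ce^{C\beta S/r_2}$ classes, within each of which they differ by at most $r_2/(4\sup_\Lambda|X_0|)$. Solutions in the same class are $r_2/2$-separated on $[0,S/(1-\beta)]$. Hence
\[
h_{\rm top}(\cK_\eps)\ge(1-\beta)(h_0-C\beta/r_2).
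\]
Since $\beta$ can be taken arbitrarily small as $\eps\to0$, the proof is complete.\qed

\section{Leapfrogging of two and three rings}\label{s5}

In regime (I) with $P=0$, we identify $Q$ with $\{z\in\C^N:\sum_kz_k=0\}$. Then
\[
H_0=-\frac1{2\pi}\sum_{k<l}\log|z_k-z_l|-\frac1{8\pi}\sum_k(\Im z_k)^2 .
\]

\subsection{The periodic orbits}

For $N=2$ the space $Q$ is the plane of configurations $(z,-z)$. For $N=3$, the plane in which $z_k=0$ and the other two points are $\pm z$ is invariant by symmetry. On each of these planes
\[
H_0=-c_1\log|z|-c_2(\Im z)^2+\text{const},\qquad c_1,c_2>0 .
\]
Along every ray, $H_0$ is a decreasing function of $|z|^2$ with positive second derivative, and it takes all real values. The level sets are therefore closed curves around $0$. For $N=3$ they are the orbits $O_k$.

The inverse function along each ray also has a positive second derivative, and hence so does the enclosed area as a function of the energy. The period $\tau_0(E)$ is a positive multiple of minus the derivative of this area. Thus $\tau_0'<0$.

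Differentiate the identity $\phi^{\tau_0(E)}q(E)=q(E)$ along the family of orbits. If the orbit is hyperbolic, this shows that $E^c$ is the tangent space of the invariant plane and that
\begin{equation}\label{pershear}
a(q,\tau_0)=-\tau_0'(E)>0 .
\end{equation}
For $N=2$ hyperbolicity is trivial, as $E^s=E^u=0$. So Corollary \ref{C} follows from Theorem \ref{T2}.

\subsection{Splitting of the separatrices}

\begin{proposition}\label{mel}
Let $N=3$ and let $E_0$ be large. Then the orbits $O_k$ are hyperbolic. For all $k\neq l$ there is a heteroclinic orbit from $O_k$ to $O_l$ that is transversal within the energy level.
\end{proposition}

\begin{proof}
We perturb the integrable motion of three point vortices \cite{Ar}. Write
\[
z_k=\frac\lambda{\sqrt3}\big(z_+e^{2\pi ik/3}+z_-e^{-2\pi ik/3}\big),\qquad W=z_+^3-z_-^3,\qquad \mathcal I=|z_+|^2+|z_-|^2 .
\]
Then $\prod_{k<l}|z_k-z_l|=\lambda^3|W|$ and $\sum_kz_k^2=2\lambda^2z_+z_-$. After a constant rescaling of time, which we now call $t$, the system becomes $\dot z_\pm=-2i\,\de_{\bar z_\pm}(\mathsf H^0+\kappa\mathsf H^1)$, where
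\[
\mathsf H^0=-\tfrac13\log|W|,\qquad\mathsf H^1=2\Re(z_+z_-)-\mathcal I,\qquad\kappa=\lambda^2/24 .
\]
We work on the level $\mathsf H^0+\kappa\mathsf H^1=-\frac13\log2$. Large $E_0$ corresponds to small $\kappa$.

\emph{Step 1: the separatrices for $\kappa=0$.} Here $\dot z_\pm=\pm i\bar z_\pm^2/\bar W$, and $\mathcal I$ is conserved. The function $\mathcal J=\log\mathcal I+2\mathsf H^0$ depends only on the ratio $z_+/z_-$. On $\mathcal I=2$, put
\[
|z_\pm|^2=1\pm b,\qquad\chi=\arg(z_+/z_-),\qquad \mathsf S=z_+^3\bar z_-^3 .
\]
Then
\[
|W|^2=2+6b^2-2(1-b^2)^{3/2}\cos3\chi .
\]
This function has three nondegenerate saddles, at $b=0$ and $\cos3\chi=-1$. They are the configurations with $z_k=0$, and they lie on the level $|W|=2$. The rest of this level consists of six arcs, three for each sign of $b$. The two signs are traversed in opposite directions of $\chi$, so there is one arc from each saddle to each other saddle.

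On these arcs $\Re \mathsf S=3b^2-1$, and
\[
\frac{\dot z_+}{z_+}=\frac{i(|z_+|^6-\bar{\mathsf S})}{4|z_+|^2},\qquad\frac{\dot z_-}{z_-}=\frac{i(|z_-|^6-\mathsf S)}{4|z_-|^2}.
\]
Thus $\dot b=-\frac12\Im\mathsf S$. Using $|\mathsf S|^2=(1-b^2)^3$, we find that $m=b^2$ satisfies $\dot m^2=m^2(3-6m-m^2)$. With a suitable origin of time,
\[
m=\frac1{1+\frac2{\sqrt3}\cosh(\sqrt3\,t)}<\frac12,\qquad z_+z_-=\sqrt{1-m}\;e^{i(\Phi(t)+\alpha)} .
\]
Here $\alpha$ is a free phase, and $\Phi$ is the odd function with
\[
\dot\Phi=\frac{2-3m-m^2}{2(1-m)}\in(0,1].
\]

\emph{Step 2: the Melnikov function.} Near the separatrices we may use $\arg(z_+z_-)$ as time and eliminate $\mathcal I$ by the energy. We obtain a time-periodic perturbation of a planar system for $z_+/z_-$ with first integral $\mathcal J$. The saddles continue to the orbits $O_k$, which are therefore hyperbolic.

By Melnikov's theorem \cite[Sections 4.5 and 4.8]{GH}, the splitting of each separatrix, measured by $\mathcal J$, is $\kappa\mathcal M(\alpha)+O(\kappa^2)$ in $C^1$. Here $\mathcal M(\alpha)$ is the integral, along the unperturbed orbit, of the derivative of $\mathcal J$ along the vector field of $\mathsf H^1$.

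Along that vector field, the derivative of $\mathcal I$ is $-8\Im(z_+z_-)$. The derivative of $\mathsf H^0$ is minus the derivative of $\mathsf H^1$ along the unperturbed flow. With $\mathcal G=\sqrt{1-m}-\dot\Phi$, the integrand is therefore
\[
-4\Im(z_+z_-)-4\frac d{dt}\Re(z_+z_-)=-4\,\mathcal G\sin(\Phi+\alpha)-4\frac d{dt}\Big[\big(\sqrt{1-m}-1\big)\cos(\Phi+\alpha)\Big].
\]
Since $\mathcal G$ is even and $\Phi$ is odd,
\[
\mathcal M(\alpha)=-8\sin\alpha\int_0^\infty\mathcal G\cos\Phi\,dt .
\]

\emph{Step 3: the integral is positive.} We have
\[
\mathcal G=\frac{m^2(7-10m-m^2)}{2(1-m)\big[2(1-m)^{3/2}+2-3m-m^2\big]}.
\]
For $m\le\frac12$, the numerator is at least $7m^2(1-m)^2$ and the denominator is at most $8(1-m)^2$. Hence $\mathcal G\ge\frac78m^2$. For $m\le\frac18$ the denominator exceeds $5$, so that $\mathcal G\le2m^2$.

On $[0,\frac\pi2]$ we have $0\le\Phi\le t$, so the integrand is nonnegative. On $[0,\frac12]$ we have $m\ge\frac13$ and $\cos\Phi\ge\frac78$. This interval contributes at least $\frac{49}{1152}>0.04$. For $t\ge\frac\pi2$ we have $m\le\sqrt3\,e^{-\sqrt3t}<\frac18$. The remaining part is thus bounded in modulus by
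\[
\int_{\pi/2}^\infty6e^{-2\sqrt3t}\,dt=\sqrt3\,e^{-\sqrt3\pi}<0.01 .
\]
The integral is positive, so $\mathcal M$ has simple zeros on all six arcs. These give the transversal heteroclinic orbits.
\end{proof}

\begin{proof}[Proof of Theorem \ref{T3}]
Let $\Lambda_0$ be the union of the three orbits $O_k$ and six transversal heteroclinic orbits, one for each ordered pair. This is a compact hyperbolic set.

By \eqref{pershear} and continuity, $a(\cdot,\tau_0)$ is bounded below by a positive constant near the $O_k$. Every orbit in $\Lambda_0$ spends only a bounded time outside such a neighborhood. By the cocycle identity there is $S$ with $a(\cdot,S)\ge2$ on $\Lambda_0$.

Let $\Lambda$ be the maximal invariant set in a small closed neighborhood of $\Lambda_0$ in the energy level. It is hyperbolic. Its invariant bundles are continuous, so $a(\cdot,S)\ge1$ on $\Lambda$ if the neighborhood is small enough. Thus $\Lambda$ has positive shear.

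Given the sequences $(k_n,m_n)$, form a pseudo-orbit as follows. Go $m_n$ times around $O_{k_n}$, plus a fixed number of additional turns. If $k_{n+1}\ne k_n$, then follow a fixed long piece of the heteroclinic orbit to $O_{k_{n+1}}$. By the shadowing lemma \cite{FH}, this pseudo-orbit is $\beta/2$-shadowed by an orbit in $\Lambda$, which is periodic if the sequences are. The set $\Lambda$ contains a horseshoe, so $h_{\rm top}(\Lambda)>0$. Theorem \ref{T2}, applied with a sufficiently small tolerance, gives all the assertions.
\end{proof}

\begin{thebibliography}{99}\small
\bibitem{Ar} H. Aref, Motion of three vortices, Phys. Fluids 22 (1979).
\bibitem{BB} A. A. Bagrets, D. A. Bagrets, Nonintegrability of Hamiltonian systems in vortex dynamics. I. The interactions of three vortex rings, Regul. Chaotic Dyn. 2 (1997), 36--42.
\bibitem{BBr} T. B. Benjamin, T. J. Bridges, Reappraisal of the Kelvin--Helmholtz problem. Part 1. Hamiltonian structure, J. Fluid Mech. 333 (1997).
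\bibitem{BK} D. Bernstein, A. Katok, Birkhoff periodic orbits for small perturbations of completely integrable Hamiltonian systems with convex Hamiltonians, Invent. Math. 88 (1987).
\bibitem{BKM} A. V. Borisov, A. A. Kilin, I. S. Mamaev, The dynamics of vortex rings: leapfrogging, choreographies and the stability problem, Regul. Chaotic Dyn. 18 (2013), 33--62.
\bibitem{BCM} P. Butt\`a, G. Cavallaro, C. Marchioro, Leapfrogging vortex rings as scaling limit of Euler equations, arXiv:2310.00732.
\bibitem{DDMW} J. D\'avila, M. del Pino, M. Musso, J. Wei, Leapfrogging vortex rings for the three-dimensional incompressible Euler equations, Comm. Pure Appl. Math. 77 (2024).
\bibitem{DHLM} M. Donati, L. E. Hientzsch, C. Lacave, E. Miot, On the dynamics of leapfrogging vortex rings, arXiv:2503.21604.
\bibitem{DR} J. Duchon, R. Robert, Global vortex sheet solutions of Euler equations in the plane, J. Differential Equations 73 (1988).
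\bibitem{FH} T. Fisher, B. Hasselblatt, \emph{Hyperbolic Flows}, European Mathematical Society, 2019.
\bibitem{GHH} C. Garc\'ia, Z. Hassainia, T. Hmidi, Time-periodic leapfrogging vortex rings in the 3D Euler equations, arXiv:2603.21644.
\bibitem{GH} J. Guckenheimer, P. Holmes, \emph{Nonlinear Oscillations, Dynamical Systems, and Bifurcations of Vector Fields}, Springer, 1983.
\bibitem{He} H. Helmholtz, \"Uber Integrale der hydrodynamischen Gleichungen, welche den Wirbelbewegungen entsprechen, J. Reine Angew. Math. 55 (1858).
\bibitem{JS} R. L. Jerrard, D. Smets, Leapfrogging vortex rings for the three dimensional Gross--Pitaevskii equation, Ann. PDE 4 (2018).
\bibitem{KH} A. Katok, B. Hasselblatt, \emph{Introduction to the Modern Theory of Dynamical Systems}, Cambridge University Press, 1995.
\bibitem{Ki} K. Kirchg\"assner, Wave-solutions of reversible systems and applications, J. Differential Equations 45 (1982).
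\bibitem{MN} C. Marchioro, P. Negrini, On a dynamical system related to fluid mechanics, NoDEA 6 (1999).
\bibitem{Me} D. Meyer, A model for the approximation of vortex rings by almost rigid bodies, arXiv:2309.07004.
\bibitem{MS} D. Meyer, C. Seis, Steady ring-shaped vortex sheets, arXiv:2409.08220.
\bibitem{MT} A. Michalke, A. Timme, On the inviscid instability of certain two-dimensional vortex-type flows, J. Fluid Mech. 29 (1967).
\bibitem{Mi} A. Mielke, Reduction of quasilinear elliptic equations in cylindrical domains with applications, Math. Methods Appl. Sci. 10 (1988).
\bibitem{NS} \emph{The Navier--Stokes equations are chaotic}, preprint, arXiv:2612.09214.
\bibitem{To} F. Torres de Lizaur, Chaos in the incompressible Euler equation on manifolds of high dimension, Invent. Math. 228 (2022).
\bibitem{VI} A. Vanderbauwhede, G. Iooss, Center manifold theory in infinite dimensions, Dynamics Reported (N.S.) 1 (1992), 125--163.
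\bibitem{Wa} E. Wahl\'en, A Hamiltonian formulation of water waves with constant vorticity, Lett. Math. Phys. 79 (2007).
\end{thebibliography}

\end{document}
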